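\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Hb}{\bar H}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

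\title{Local behaviors in solvable extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field and $G$ a finite solvable group. A $G$-extension of $K$ has one conductor for each type of tame inertia. We count the extensions whose conductors lie in a box with polynomially related sides. We prove that a weak upper bound on the average torsion in certain class groups implies an asymptotic formula with an explicit constant. The same bound implies that the local probabilities obey the law found by Wood for abelian groups: they are independent and given by local masses, once we condition on viability at the infinite places and the places dividing $|G|$. We verify the bound unconditionally when all chief factors of $G$ are central except at most one of order $3$. For every solvable group it follows from the $\ell$-torsion conjecture, or from the upper bound $O(x^{1+\epsilon})$ for solvable extensions ordered by the product of their ramified primes. No Riemann hypothesis is used.
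\end{abstract}

\section{Introduction}

Fix a finite group $G$ and a prime $p$. How is the completion at $p$ of a random $G$-extension of $\Q$ distributed, and are the completions at different primes independent? For abelian $G$, Wood \cite{Wood} showed that the answer depends on how the extensions are ordered. For a fair ordering, such as the product of the ramified primes, she proved three things: the count has an asymptotic formula whose constant is an Euler product, the local probabilities are simple, and they are as independent as the Grunwald--Wang theorem allows. She asked when the same is true for other groups. One obstacle is well known: a count of solvable extensions includes a count of torsion in class groups. In this paper we show that, for solvable groups and for the boxes defined below, the size of this torsion is the only obstacle.

A \emph{$G$-extension} is a Galois extension together with an identification of its Galois group with $G$. We take $G$ solvable and non-trivial throughout. For each conjugacy class $c$ of non-trivial cyclic subgroups of $G$, let $\f_c(L)$ be the product of the primes $p\nmid |G|$ whose inertia group in $L/\Q$ lies in $c$. Away from $|G|$, the discriminant, the Artin conductors and the product of the ramified primes are all monomials in the $\f_c$. Following Ellenberg and Venkatesh \cite{EV} and Gundlach \cite{Gun}, we order by all the $\f_c$ at once. Fix $0<\vartheta<1$ and $U\geq 1$. For $X=(X_c)_c$ put $|X|=\prod_c X_c$, and let $E(X)$ be the set of isomorphism classes of $G$-extensions with $\vartheta X_c<\f_c(L)\leq X_c$ for all $c$. We write $X\ra\infty$ to mean
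\begin{equation}\label{E:range}
|X|\ra\infty \quad\text{with}\quad X_c\geq |X|^{1/U}\text{ for all } c.
\end{equation}
A \emph{specification} $\Sigma$ on a finite set $S$ of places is a choice of a Galois $G$-algebra $\Sigma_v$ over $\Q_v$ for each $v\in S$. Its probability is
\begin{equation}\label{E:prob}
\Pr(\Sigma)=\lim_{X\ra\infty}\frac{\#\{L\in E(X)\mid L_v\cong\Sigma_v\text{ for all }v\in S\}}{\#E(X)}.
\end{equation}

Fix a chief series $G=G_0\supset G_1\supset\dots\supset G_r=1$ with factors $A_i=G_{i-1}/G_i$. We say that $G$ has \emph{small torsion} if for every $i$ and every $\epsilon>0$,
\begin{equation}\label{E:T}
\sum_{L}|\Hom_G(\Cl(L),A_i)|\ll_\epsilon x^{1+\epsilon},
\end{equation}
where $L$ runs over the $G/G_{i-1}$-extensions whose ramified primes have product at most $x$.

\begin{theorem}\label{T:Q}
Suppose that $G$ has small torsion. Then $\#E(X)$ is asymptotic to a positive constant times $|X|$, and the limits \eqref{E:prob} exist. For $p\nmid |G|$, the probability of $\Sigma_p$ is proportional to $1/|\Aut\Sigma_p|$ if $\Sigma_p$ is unramified and to $1/(p|\Aut\Sigma_p|)$ if it is ramified. Specifications at distinct primes not dividing $|G|$ are independent.
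\end{theorem}

\begin{corollary}
If $G$ has small torsion and $p\nmid |G|$, then, given that $p$ is unramified, its Frobenius class is distributed as in the Chebotarev density theorem.
\end{corollary}

\begin{theorem}\label{T:small}
The group $G$ has small torsion in each of the following cases.
\begin{enumerate}
\item All chief factors of $G$ are central, except at most one of order $3$.
\item The $\ell$-torsion conjecture holds for solvable extensions: for each prime $\ell$ we have $|\Cl(L)[\ell]|\ll_\epsilon |\operatorname{Disc}L|^\epsilon$ as $L$ ranges over solvable extensions of a fixed degree.
\item For every solvable group $G'$, there are $O_\epsilon(x^{1+\epsilon})$ extensions with group $G'$ whose ramified primes have product at most $x$.
\end{enumerate}
\end{theorem}

So Theorem~\ref{T:Q} is unconditional for nilpotent groups, for $\Z/3\Z\rtimes P$ with $P$ any $2$-group, and for the product of such a group with any nilpotent group. This includes the dihedral and dicyclic groups of order $3\cdot 2^k$, and the group $C_3\wr C_2$ of Kl\"uners' counterexample \cite{Klu}. For a general solvable group the theorem is conditional: we do not prove \eqref{E:T}. We also do not treat boxes outside the range \eqref{E:range}. For the product of the ramified primes we therefore get a lower bound with the expected constant, and an asymptotic formula only after removing the extensions with a very small conductor $\f_c$ (Section~\ref{S:rad}).

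\subsection{Other base fields}
Now let $K$ be a number field. The classes $c$ are replaced by the \emph{ramification types} of Subsection~\ref{SS:res}, the $\f_c$ are ideals, and we bound their norms. Small torsion is defined as before, and Theorem~\ref{T:small} holds over $K$.

Let $S_0$ be the set of places that are infinite or divide $|G|$. Give $\Sigma_v$ the mass
$$
m_v(\Sigma_v,s)=\begin{cases} |\Aut\Sigma_v|^{-1}Nv^{-s} &\text{if $v\notin S_0$ and $\Sigma_v$ is ramified,}\\ |\Aut\Sigma_v|^{-1} &\text{otherwise.}\end{cases}
$$
Let $P$ be the product over all $v$ of the probability measures proportional to $m_v(\cdot,1)$. As in \cite{Wood}, a specification is \emph{viable} if some $G$-extension realizes it. Let $\mathcal A$ be the event that the components at $S_0$ form a viable specification.

\begin{theorem}\label{T:K}
If $G$ has small torsion over $K$, then $\Pr(\Sigma)=P(\Sigma\mid\mathcal A)$ for every specification $\Sigma$.
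\end{theorem}

The asymptotic formula, with its constant, is Theorem~\ref{T:main}.

\subsection{History of the problem and previous work}
The abelian theory is due to M\"aki, Taylor, Wright and Wood; see \cite{Wood}. Malle \cite{Mal} and Bhargava \cite{Bha} made predictions for other groups. Loughran and Santens \cite{LS} predicted the constant and the local probabilities in general, in terms of a Brauer group, and our constant has the form they predict. Altu\u{g}, Shankar, Varma and Wilson \cite{ASVW} counted $D_4$-fields by conductor. Koymans and Pagano \cite{KP} showed that the naive prediction for the product of the ramified primes can fail.

Gundlach \cite{Gun} conjectured that $\#E(X)\sim C|X|$ whenever all $X_c$ tend to infinity, and proved this for abelian groups. Over $\Q$, the count by all invariants is known for $S_3$ \cite{ST}, $D_4$ \cite{HZ} and $Q_8$ \cite{Han}. The methods of \cite{ALOWW} and \cite{AB} apply to many more groups, in orderings where most of the ramification lies in a proper normal subgroup. Alberts \cite{Alb} showed that the $\ell$-torsion conjecture gives Malle's upper bound, up to $x^\epsilon$, for solvable groups. Demeio \cite{Dem} recently determined the viable specifications for all solvable groups, extending Shafarevich's theorem. His result is unconditional and concerns existence.

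Our proof borrows several ideas. Poisson summation over an abelian layer comes from \cite{Wood} and its predecessors, and from Alberts and O'Dorney \cite{AO} in cohomological form. Linked variables come from Heath-Brown \cite{HB} and Fouvry and Kl\"uners \cite{FK}, and the sums over impure labels below are spin sums in the sense of \cite{FIMR}. Our twists are a group-cohomological form of the horizontal Brauer group of \cite{Dem}. Their phases are arithmetic Chern--Simons invariants \cite{Kim}, and Lemma~\ref{L:poisson} is related to the duality in \cite{Eic}. Taking differences of such a phase is an analytic counterpart of the variation arguments of Smith \cite{Smi} and Demeio.

\subsection{Outline of the paper}
We sum over one layer $A_i$ at a time, starting from $A_r$. Summing over a layer leaves a phase, which we call a twist, on the extensions with group $G/G_{i-1}$. The induction must therefore handle twisted sums. In Section~\ref{S:main} we define these sums, state three propositions and a lemma about them, and deduce the main theorem. Section~\ref{S:proofs} proves those four statements. Section~\ref{S:rad} treats the product of the ramified primes, Section~\ref{S:small} proves Theorem~\ref{T:small}, and Section~\ref{S:further} lists some questions.

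\section{Statement and proof of the main theorem}\label{S:main}

\noindent{\bf Notation.} Let $n=|G|$, and let $\mu$ be the group of roots of unity in $\bar K$ of order dividing a power of $n$, written additively. Let $\Gamma=\Gal(\bar K/K)$ and $\Delta=\Gal(K(\mu)/K)$. Fix decomposition groups $\Gamma_v$ and Frobenius elements $\tau_v$. Let $\Gamma_T$ be the largest quotient of $\Gamma$ unramified outside $T$. Our profinite groups come with a map to $\Delta$, through which they act on $\mu$, and homomorphisms commute with these maps. Cochains are continuous and normalized. We write $e(x)=e^{2\pi ix}$. We use local duality, Poitou--Tate duality and the vanishing of $H^3(K,\bar K^\times)$ as in \cite[Chapter I]{Mil} and \cite[Chapter VIII]{NSW}.

\subsection{Ramification types and residues}\label{SS:res}
Let $B$ be a profinite group over $\Delta$. Let $M$ be a finite normal subgroup of exponent dividing $n$ with trivial image in $\Delta$. Then $B$ acts on $M(-1)=\Hom(\mu_n,M)$ by $(sg)(\zeta)=sg(s^{-1}\zeta)s^{-1}$. Write $B_g$ for the stabilizer of $g$. If $v\notin S_0$ and $\tilde\rho:\Gamma_v\ra B$ is unramified modulo $M$, then its restriction to inertia factors through the tame character with values in $\mu_n$. This gives an element $g\in M(-1)$, the \emph{inertia} of $\tilde\rho$, and $\tilde\rho$ is determined by $g$ and by $\tilde\rho(\tau_v)\in B_g$. The \emph{ramification types} of $G$ are the non-trivial orbits of $G\times\Delta$ on $G(-1)$.

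Let $\beta\in C^2(B,\mu)$ be a cochain with $d\beta$ inflated from $B/M$. Pull $\beta$ back along the two homomorphisms $\mu_n\rtimes B_g\ra B$ given by $(\zeta,s)\mapsto g(\zeta)s$ and $(\zeta,s)\mapsto s$. The difference is a cocycle that vanishes on $B_g$. Since $H^2(\mu_n,\mu)=0$, its class is an element of $H^1(B_g,\Hom(\mu_n,\mu))$. We view it as a homomorphism
$$
\partial_g\beta:B_g\ra\tfrac1n\Z/\Z .
$$

\begin{lemma}\label{L:res}
With a suitable sign in this identification, the following hold.
\begin{enumerate}
\item If $s\in B_g$ acts trivially on $\mu$, then $\beta(s,g(\zeta))-\beta(g(\zeta),s)=\pm n\partial_g\beta(s)\cdot\zeta$ for $\zeta\in\mu_n$.
\item If $\tilde\rho$ has inertia $g$ and $\gamma_v$ is an unramified cochain with values in $\mu$ such that $d\gamma_v=\tilde\rho^*d\beta$, then $\inv_v(\tilde\rho^*\beta-\gamma_v)=\partial_g\beta(\tilde\rho(\tau_v))$.
\item Let $\pi_v:\Gamma_v\ra B/M$ be unramified. The sum of $|M|^{-1}e(\inv_v(\tilde\rho^*\beta-\gamma_v))$ over the lifts of $\pi_v$ with inertia in the orbit of $g$ is the trace of $\pi_v(\tau_v)$ on $(\Ind_{B_g}^B e(\partial_g\beta))^M$. This representation is zero or monomial. It has a trivial constituent only if $\partial_g\beta=0$.
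\end{enumerate}
\end{lemma}
\begin{proof}
For (1), restrict to the abelian group generated by $\mu_n$ and $s$, where the class is given by the commutator of the cocycle. For (2), factor $\tilde\rho$ through $\mu_n\rtimes\hat\Z\ra\mu_n\rtimes B_g$. Since $H^2(\hat\Z,\mu)=0$, we may take for $\gamma_v$ the pullback of $\beta$ to $\hat\Z$. The class is then the cup product of an unramified character with the Kummer class of a uniformizer. For (3), use (2) and the formula for an induced character.
\end{proof}

\subsection{Statement of the main theorem}
Let $\cB$ be the group of classes in $H^2(G\times\Delta,\mu)$ that vanish on $\Delta$ and have $\partial_g\beta=0$ for all $g$. It is finite, because $\Delta$ is topologically finitely generated. We regard $\Sigma_v$ as a $G$-conjugacy class of homomorphisms $\Gamma_v\ra G\times\Delta$, and put $\langle\beta,\Sigma\rangle=\sum_{v\in S}\inv_v(\Sigma_v^*\beta)$. By Lemma~\ref{L:res}(2), only $v\in S_0$ contribute when $\beta\in\cB$. Let $b$ be the number of ramification types, and let
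$$
\mathfrak c=\lim_{s\ra1^+}(s-1)^b\prod_v\sum_{\Sigma_v}m_v(\Sigma_v,s)>0 .
$$

\begin{theorem}\label{T:main}
Suppose that $G$ has small torsion over $K$, and let $\Sigma$ be a specification on $S\supset S_0$. As $X\ra\infty$, the number of $L\in E(X)$ satisfying $\Sigma$ is $(C_\Sigma+o(1))(1-\vartheta)^b|X|$, where
$$
C_\Sigma=\frac{|Z(G)|}{|\Hom(G,K^\times)|}\,\mathfrak c\,P(\Sigma)\sum_{\beta\in\cB}e(\langle\beta,\Sigma\rangle).
$$
\end{theorem}

The last sum is $|\cB|$ if $\Sigma$ is orthogonal to $\cB$ and is $0$ otherwise. A viable $\Sigma$ is orthogonal to $\cB$ by reciprocity, and the theorem gives the converse. So Theorem~\ref{T:main} implies Theorems~\ref{T:K} and~\ref{T:Q}.

\subsection{Twisted sums over one layer}\label{SS:layer}
Let $B\ra H\ra\Hb\ra\Delta$ be surjections such that $\ker(B\ra\Delta)$ is finite and solvable, of exponent dividing $n$. Suppose that $A=\ker(H\ra\Hb)$ is an elementary abelian $\ell$-group on which $\Hb$ acts irreducibly. Put
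$$
N=\ker(B\ra H),\qquad M=\ker(B\ra\Hb),\qquad A'=\Hom(A,\mu).
$$
A \emph{twist for $H$} is a cochain $\beta\in C^2(B,\mu)$ such that $\alpha=d\beta$ is inflated from $H$.

Suppose given, for each $v$, a set $\Sigma_v$ of homomorphisms $\Gamma_v\ra B$ that is stable under conjugation by $M$, and that consists of the unramified ones for almost all $v$. For $\rho:\Gamma\ra H$ choose $\gamma\in C^2(\Gamma,\bar K^\times)$ with $d\gamma=\rho^*\alpha$, and set
$$
W_\beta(\rho)=\prod_v w_v(\rho_v,\gamma_v),\qquad
w_v(\rho_v,\gamma_v)=\frac1{|N|}\sum_{\substack{\tilde\rho\in\Sigma_v\\ \tilde\rho\text{ lifts }\rho_v}}e\bigl(\inv_v(\tilde\rho^*\beta-\gamma_v)\bigr).
$$
Almost all factors are $1$. By reciprocity the product does not depend on $\gamma$. It is unchanged if we add to $\beta$ a coboundary or a cochain inflated from $H$, and $|W_\beta|\leq W_0$. Twists for $\Hb$ and their weights are defined in the same way, with $M$ in place of $N$.

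The sets $\Sigma_v$ will depend on a tuple $\bff=(\f_j)$ of boundedly many \emph{variables}. These are squarefree, pairwise coprime ideals, prime to $S$, with $N\f_j\leq X_j$. Let $V=\prod X_j$. There are three kinds of variable.

The \emph{outer} variables form a tuple $\bt$; let $T$ be the union of $S$ and the primes dividing $\bt$. For each $\bt$ in some set we are given the $\Sigma_v$ for $v\in T$, and one surjection $\pi=\pi_\bt:\Gamma_T\ra\Hb$. We assume $|H^1(\Gamma_T,A)|\leq h$. By Poitou--Tate duality, the orders of $H^1(\Gamma_T,A)$ and $H^1(\Gamma_T,A')$ agree up to a factor $O(V^\epsilon)$. Adding the primes of other variables to $T$ also changes them by a factor $O(V^\epsilon)$.

Each remaining variable $\f_j$ comes with a $B$-stable set $c_j\subset M(-1)\setminus\{1\}$. Either the image of $c_j$ in $A(-1)$ is a single non-zero orbit, and $\f_j$ is \emph{active}, or the image is zero, and $\f_j$ is \emph{passive}. For $v\mid\f_j$, the set $\Sigma_v$ consists of the homomorphisms with inertia in $c_j$. At all other $v\notin T$ it consists of the unramified ones.

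For a coefficient $\phi(\bff)\ll V^\epsilon$, and twists $\beta$ for $H$ and $\bar\beta$ for $\Hb$, put
$$
\cS(\beta,\phi)=\sum_\bff\phi(\bff)\sum_{\rho\text{ lifts }\pi_\bt}W_\beta(\rho),\qquad
\bar\cS(\bar\beta,\phi)=\sum_\bff\phi(\bff)W_{\bar\beta}(\pi_\bt).
$$
Fix $\eta>0$ and let $Z\geq V^\eta$. A quantity is \emph{negligible} if it is $O(h^CV^{1-\delta})$. Here and below $C$ is large and $\delta$ is small and positive, and both may change from line to line. They depend on $K$, $S$, the groups and the twists, and $\delta$ also depends on $\eta$. When we split a variable into factors we restrict each factor to a dyadic range, which costs a factor $V^\epsilon$.

\subsection{Linear twists and labels}\label{SS:linear}
We use the Hochschild--Serre filtration \cite{HS}, in which $F^pC^*(H,\mu)$ consists of the cochains that factor through $\Hb$ in their last $p$ arguments. It has $E_1^{p,q}=C^p(\Hb,H^q(A,\mu))$. Call $\beta$ \emph{linear} if the class of $\alpha$ lies in $F^2H^3(H,\mu)$.

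A set-theoretic section of $H\ra\Hb$ gives a coordinate $\varepsilon:H\ra A$, and $\theta=d\varepsilon$ is a cocycle of $\Hb$. The differential on $E_2^{2,1}$ is, up to sign, the cup product with $\theta$. So after changing a linear $\beta$ by a cochain inflated from $H$ we may assume
\begin{equation}\label{E:normal}
\alpha=\varepsilon\cup\theta'+\alpha_0,\qquad \theta'\in Z^2(\Hb,A'),\quad\alpha_0\in C^3(\Hb,\mu).
\end{equation}

A \emph{slope} is an element $\omega$ of $E_2^{0,2}=H^2(A,\mu)^{\Hb}$, that is, an equivariant alternating form on $A$. It is represented by a cochain $\lambda_\omega\in C^2(H,\mu)$ with $d\lambda_\omega\in F^2C^3$, and we may arrange that $d\lambda_\omega$ has the shape \eqref{E:normal}. We take $\lambda_0=0$. Then $\beta_\omega=\beta-\lambda_\omega$ has the same weights as $\beta$, and satisfies \eqref{E:normal} with some $\theta'_\omega$.

The \emph{descendants} of $\beta$ are the cochains $\beta_\omega+\varepsilon\cup\kappa$, where $\omega$ is a slope and $\kappa\in C^1(\Hb,A')$ is a solution of $d\kappa=\theta'_\omega$, taken modulo coboundaries. They form a finite list of twists for $\Hb$. The terms $E_1^{0,2}$ and $E_1^{1,1}$ show that the pairs $(\omega,\kappa)$ correspond bijectively to the $\lambda\in C^2(H,\mu)$ with $\alpha-d\lambda$ inflated from $\Hb$, modulo coboundaries and cochains inflated from $\Hb$. A non-linear twist admits no such $\lambda$, and we say it has no descendants.

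Assume \eqref{E:normal} and let $v\notin T$. Choose unramified cochains $\kappa_v$ and $\gamma_v^0$ with $d\kappa_v=\pi^*\theta'$ and $d\gamma^0_v=\pi^*\alpha_0+\pi^*\theta\cup\kappa_v$. Then $\beta+\varepsilon\cup\kappa_v-\gamma_v^0$ is a cocycle on $\hat\Z\times_{\Hb}B$. Hence
$$
w_v(\rho_v):=w_v(\rho_v,\gamma_v^0-\rho_v^*\varepsilon\cup\kappa_v)
$$
is a function on the $A$-conjugacy classes of lifts of $\pi_v$. The classes with a given inertia $a\in A(-1)$ form a torsor under $H^1_{\rm ur}(K_v,A)$. Identify $A'(-1)$ with $\Hom(A,\Q/\Z)$ and $A(-1)$ with $\Hom(A',\Q/\Z)$. Fourier expansion gives
$$
w_v=\sum_{(a,a^*)}w_{v,a,a^*},\qquad w_{v,a,a^*}(\rho_v+u)=e\bigl(a^*(u(\tau_v))\bigr)w_{v,a,a^*}(\rho_v)\quad\text{for $u$ unramified}.
$$
Here $(a,a^*)$ runs over the elements of $A(-1)\oplus A'(-1)$ fixed by $\tau_v$, and $w_{v,a,a^*}$ is supported on inertia $a$. We call $(a,a^*)$ a \emph{label}. We record three facts.
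\begin{itemize}
\item[(L1)] Let $\bar w_v$ be the average over $H^1_{\rm ur}(K_v,A)$ of the weight for the twist $0$. Then $|w_{v,a,a^*}|\leq\bar w_v$.
\item[(L2)] Only labels with $a^*\circ a=0$ occur. Indeed, by Lemma~\ref{L:res}(1) and (2), multiplying $\tilde\rho(\tau_v)$ by an element of the image of its inertia does not change the invariant.
\item[(L3)] Passing from $\beta$ to $\beta_\omega$ changes the label $(a,a^*)$ to $(a,a^*-\omega(a))$, where $\omega:A(-1)\ra A'(-1)$ is the map induced by the form, with a suitable sign. This is Lemma~\ref{L:res}(1) and (2) for the difference of the two cocycles, which restricts to $\lambda_\omega$ on $A$.
\end{itemize}

A label \emph{lies on} $\omega$ if $a^*=\omega(a)$. It is \emph{impure} if $a\neq0$ and it lies on no slope. Its \emph{type} is its $\Hb$-orbit, so there are at most $|A|^2$ types. Two types are \emph{linked} if the submodules they generate are not orthogonal for the perfect symmetric form $a_2^*\circ a_1+a_1^*\circ a_2$.

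\begin{lemma}\label{L:link}
A non-zero type on $\omega$ is linked with every type not on $\omega$. An impure type is linked with itself.
\end{lemma}
\begin{proof}
The graph of $\omega$ is irreducible and is its own orthogonal complement, which gives the first claim. Suppose a type with $a\neq0$ generates an isotropic submodule. This submodule maps onto $A(-1)$, so it is the graph of an equivariant form $\omega$ with $\omega(u,u')=-\omega(u',u)$. The map $u\mapsto\omega(u,u)$ is then additive, and it vanishes on a generating set by (L2). So $\omega$ is a slope.
\end{proof}

Expanding the weights at the primes of the active and passive variables writes $\cS$ as a sum over labelled ideals. A \emph{component} is the labelled ideal formed by the primes of one variable whose labels have one type. We can now state the results to be proved in Section~\ref{S:proofs}.

\begin{proposition}\label{P:pure}
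Let $\beta$ be linear and let $\f_1,\dots,\f_k$ be active. Suppose that $\phi$ is supported on $N\f_1>Z$, and that as a function of each $\f_j$ with $j\leq k$ it is a constant times the indicator function of an interval of norms. Let $R_Z(\phi)$ be the part of $\cS(\beta,\phi)$ in which, for each $j\leq k$ and each slope $\omega$, the primes of $\f_j$ with labels on $\omega$ have product of norm at most $Z$. Then, up to a negligible error,
$$
\cS(\beta,\phi)=\frac{|A|}{|A'^{\Hb}|}\sum_{\text{descendants }\bar\beta}\bar\cS(\bar\beta,\phi)+R_Z(\phi).
$$
If the labels on $\f_1$, and possibly on other variables, are required to lie on $0$, then the same holds with only the descendants of slope $0$ and with $R_Z=0$.
\end{proposition}

\begin{proposition}\label{P:linked}
Let $\beta$ be linear, and let $x$ and $y$ be two distinct components with linked types. Consider the part of $\cS$ with $Nx>Z$ and $Ny>Z$. Suppose that once all other data are fixed, its coefficient is $\phi_1(x)\phi_2(y)$ times the indicator function of a Boolean combination of $O(1)$ inequalities $u(x)\leq u'(y)$. Then this part is negligible.
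\end{proposition}

We will use the following consequence. If $k>|A|^2$ and $N\f_j>Z^C$ for all $j\leq k$, then in $R_Z$ each of these $\f_j$ has an impure component of norm greater than $Z$. Two of these components have the same type. So Lemma~\ref{L:link} and Proposition~\ref{P:linked} show that
\begin{equation}\label{E:pigeon}
R_Z\text{ is negligible,}
\end{equation}
provided that the coefficient depends on $\f_1,\dots,\f_k$ only through $O(1)$ inequalities of the form $\prod_ju_j(\f_j)\leq1$, with the $u_j$ positive.

\begin{proposition}\label{P:nonlinear}
Let $\beta$ be non-linear. Suppose that there are at least $|A|^2+3$ active variables $\f_1,\f_2,\dots$, all of norm greater than $Z$, and that the images of $c_3,c_4,\dots$ cover $A(-1)\setminus\{0\}$. Suppose that $\phi$ depends on $\f_1$ only through $O(1)$ inequalities $\prod_ju_j(\f_j)\leq1$. Then $\cS(\beta,\phi)$ is negligible.
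\end{proposition}

\begin{lemma}\label{L:fiber}
Fix one outer tuple, put $h=|H^1(\Gamma_T,A)|$, and suppose that some active variable has $X_j\geq Z$. The number of choices of the active variables together with a lift of $\pi$ that has the corresponding inertia outside $T$ is $O(V^\epsilon h^{1-\delta}\prod_{j\text{ active}}X_j)$.
\end{lemma}

\subsection{Proof of Theorem~\ref{T:main}}
The specification fixes the part of each $\f_c$ supported in $S$. We divide $X_c$ by the norm of that part and take the $\f_c$ prime to $S$. Let $V=|X|$, $B=G\times\Delta$ and $H_i=(G/G_i)\times\Delta$. A type is in \emph{layer $i$} if it lies in $G_{i-1}(-1)$ but not in $G_i(-1)$.

Let $\cP_i$ be the set of pairs $(\bt,\rho)$ of the following kind. The tuple $\bt$ consists of the $\f_c$ in layers at most $i$, lying in the box. The map $\rho:\Gamma\ra H_i$ has inertia in the image of $c$ at the primes of $\f_c$, and is unramified elsewhere outside $S$. Every such $\rho$ is surjective: its inertia groups outside $S$ meet every conjugacy class of $G/G_i$, and so generate $G/G_i$ by Jordan's lemma. Let $V_i$ be the product of the $X_c$ in layers at most $i$.

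\medskip\noindent{\bf Step 1: removing large class groups.}
For $(\bt,\pi)\in\cP_{i-1}$ put $h_i(\pi)=|H^1(\Gamma_T,A_i)|$. By \eqref{E:T} and the comparison \eqref{E:compare} below, $\sum_{\cP_{i-1}}h_i\ll V_{i-1}V^\epsilon$. Let $\sigma>0$ be small, to be chosen last. Call an element of $\cP_i$ \emph{regular} if for each $j\leq i$ its image in $\cP_{j-1}$ has $h_j\leq V^\sigma$.

There are $O(V_{j-1}V^{\epsilon-\sigma})$ elements of $\cP_{j-1}$ with $h_j>V^\sigma$. By Lemma~\ref{L:fiber} and H\"older's inequality, a subset of $\cP_{i-1}$ of size $V_{i-1}V^{-s}$ has a preimage in $\cP_i$ of size $O(V_iV^{\epsilon-s\delta})$. So the number of irregular elements of $\cP_r$ is $O(V^{1-\delta'})$ for some $\delta'>0$.

For a twist $\beta$ for $H_i$, and a function $\phi\ll V^\epsilon$ of the $\f_c$ in layers greater than $i$, put
$$
N_i(\beta,\phi)=\sum_{\bff\text{ in the box}}\phi(\bff)\sum_{\substack{\rho:\Gamma\ra H_i\\ \text{regular}}}W_\beta(\rho).
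$$
The number of surjections $\Gamma\ra G$ that we want is $N_r(0,1)+o(V)$.

\medskip\noindent{\bf Step 2: conductors with few factors.}
Fix $\epsilon_0>0$, a layer $i$, and a type $c$ in it. Put $\f=\f_c$, $Y=X_c$ and $k=|A_i|^2+3$. We choose small numbers $\eta_{k+1},\eta_k,\dots,\eta_1$ in this order, each much smaller than the one before, and put $z_j=Y^{\eta_j}$. For $j\leq k$, call $\f$ \emph{$j$-thin} if the product of its primes of norm at most $z_{j+1}^{1/3}$ has norm at most $z_j$.

Suppose that $\f$ is not $j$-thin for any $j$. Order the primes by norm, breaking ties in a fixed way, and let $\fa_j$ be the shortest initial segment of $\f$ with $N\fa_j>z_j$. Then $N\fa_j\leq z_jz_{j+1}^{1/3}\leq z_{j+1}^{1/2}$. So
\begin{equation}\label{E:factor}
\f=\fa_1\cdot(\fa_2/\fa_1)\cdots(\f/\fa_k)
\end{equation}
is a factorization into $k+1$ ideals of norm greater than $z_1$. The tuples that arise are described by $O(1)$ inequalities between norms, smallest primes and largest primes of the factors. These have the form allowed in \eqref{E:pigeon} and Proposition~\ref{P:nonlinear}.

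A $j$-thin $\f$ is a product $\fm\fn$, where $N\fm\leq z_j$ and $\fn$ has at most $3/\eta_{j+1}$ prime factors, all of norm greater than $z_{j+1}^{1/3}$. Let $a_c(v)$ be $|G|^{-1}$ times the number of homomorphisms $\Gamma_v\ra B$ of type $c$, and extend $a_c$ multiplicatively. By Lemma~\ref{L:res}(3), $a_c(v)$ is the number of primes of degree one over $v$ in a fixed subfield of $K(\mu_n)$. Selberg's sieve \cite[Chapter 6]{IK} gives weights $\nu_j(\fn)=(\sum_{\fd\mid\fn}\varrho_\fd)^2$, with $\varrho_1=1$, $|\varrho_\fd|\leq1$ and $\varrho_\fd=0$ for $N\fd>z_{j+1}^{1/3}$, such that $\sum_{N\fn\leq y}a_c(\fn)\nu_j(\fn)\ll y/\log z_{j+1}$ for $y\geq Y^{1/2}$. Put
$$
\tilde\nu_i(\f)=\sum_{j=1}^kC^{1/\eta_{j+1}}\sum_{\f=\fm\fn,\ N\fm\leq z_j}\nu_j(\fn).
$$
Since $\sum_{N\fm\leq z}a_c(\fm)/N\fm\ll\log z$, we can choose the $\eta_j$ so that
\begin{equation}\label{E:sieve}
\sum_{N\f\leq Y}a_c(\f)\tilde\nu_i(\f)\ll Y\sum_jC^{1/\eta_{j+1}}\frac{\eta_j}{\eta_{j+1}}\leq\epsilon_0Y .
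\end{equation}

\medskip\noindent{\bf Step 3: summing over one layer.}
We claim that for $\sigma$ small enough,
\begin{equation}\label{E:step}
N_i(\beta,\phi)=\frac{|A_i|}{|A_i'^{B}|}\sum_{\text{descendants }\bar\beta}N_{i-1}(\bar\beta,\phi)+O\bigl(N_{i-1}(0,|\phi|\tilde\nu_i)\bigr)+o(V),
\end{equation}
where the implied constant in the middle term does not depend on $\epsilon_0$.

Apply Subsection~\ref{SS:layer} with $H=H_i$ and $\Hb=H_{i-1}$. The variables in layers below $i$ are outer, those in layer $i$ are active, and the rest are passive. Regularity lets us take $h=V^\sigma$, and leaves $O(V^{C\sigma})$ choices of $\pi$ for each $\bt$. So $N_i$ is a sum of $O(V^{C\sigma})$ sums $\cS$, and negligible errors add up to $o(V)$ when $\sigma$ is small. In the resulting sums over $\pi$, we may drop the condition $h_i(\pi)\leq V^\sigma$ at a cost of $O(V^{1+\epsilon-\sigma})$.

Suppose that $\beta$ is not linear. Every element of $A_i(-1)$ lifts to $G_{i-1}(-1)$, so Proposition~\ref{P:nonlinear} applies after the factorization \eqref{E:factor}. Only the thin $\f$ remain.

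Suppose that $\beta$ is linear. Apply Proposition~\ref{P:pure} to the single variable $\f$, with $Z=z_1^{1/C}$. This gives the main term of \eqref{E:step} and a remainder $R_Z$. The part of $R_Z$ where $\f$ is not thin is negligible by \eqref{E:factor} and the argument for \eqref{E:pigeon}. Now consider the part where $j$ is the first index for which $\f$ is $j$-thin. There we may replace $R_Z$ by $R_{z_j}$. Indeed, each term of the difference has a component of $\f$ on some slope with norm greater than $Z^{1/C}$, and an impure component with norm greater than $Z$. Thinness is an inequality for a multiplicative function, so Lemma~\ref{L:link} and Proposition~\ref{P:linked} apply. For $\f=\fm\fn$, the condition defining $R_{z_j}$ says exactly that all labels on $\fn$ are impure. So the labels on $\fm$ and on the other variables can be summed back to the full weights $w_v$.

In both cases we now take absolute values. At the primes of $\fn$ the weight is at most $C\bar w_v$, by (L1) in the linear case and directly in the non-linear case. Elsewhere it is at most the untwisted weight. So the $j$-thin terms are bounded by $C^{1/\eta_{j+1}}$ times the untwisted sum over $\f=\fm\fn$ with $N\fm\leq z_j$, with coefficient $|\phi|\nu_j(\fn)$ and with weights $\bar w_v$ on $\fn$. Note that $\bar w_v$ is the part of the untwisted weight with labels on $0$.

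Expand $\nu_j$ as a sum over divisors $\fd$ of $\fn$ with $N\fd\leq z_{j+1}$. Apply the last statement of Proposition~\ref{P:pure} to the variable $\fn/\fd$, whose norm exceeds $Y^{1/2}$. Then reassemble $\nu_j$, and use $\nu_j\geq0$ and $|W_{\bar\beta}|\leq W_0$. This gives the middle term of \eqref{E:step}.

\medskip\noindent{\bf Step 4: the main term.}
Iterate \eqref{E:step}, applying it to its own error terms as well. At level $0$ the untwisted weight is a constant times $\prod_ca_c(\f_c)$. So by \eqref{E:sieve}, every term containing some $\tilde\nu_i$ is $O(\epsilon_0V)$. Up to this error, $N_r(0,1)$ is a combination of sums $N_0(\beta,1)$, and we compute its coefficients.

Let $\cB_i=H^2(C^*(B,\mu)/C^*(H_i,\mu))$. This is the group of twists for $H_i$ modulo coboundaries and inflated cochains. Let $R=H^2(C^*(H_i,\mu)/C^*(H_{i-1},\mu))$ and $\hat G_i=\Hom(G_i,\mu)^B$. The long exact sequence for these three quotient complexes is
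$$
0\ra A_i'^B\ra\hat G_{i-1}\ra\hat G_i\ra R\ra\cB_{i-1}\ra\cB_i .
$$
The descendants of $\beta\in\cB_i$, if there are any, are indexed by a torsor under $R$. They cover each preimage of $\beta$ in $\cB_{i-1}$ exactly $|\hat G_i||A_i'^B|/|\hat G_{i-1}|$ times. Multiplying over $i$, each element of $\cB_0=H^2(G\times\Delta,\mu)/H^2(\Delta,\mu)$ occurs with coefficient $|G|/|\Hom(G,K^\times)|$.

If $\beta\in\cB_0$ has $\partial_g\beta\neq0$ for some $g$ of type $c$, then the sum over $\f_c$ cancels, by Lemma~\ref{L:res}(3) and \eqref{E:convex} below. So $N_0(\beta,1)=o(V)$. If $\beta\in\cB$, then
$$
N_0(\beta,1)=\frac{e(\langle\beta,\Sigma\rangle)}{\prod_{v\in S}|\Aut\Sigma_v|}\sum_{\bff}\prod_ca_c(\f_c).
$$
The Dirichlet series $\prod_{v\notin S}(1+\sum_ca_c(v)Nv^{-s_c})$ is a product of $b$ Dedekind zeta functions, one in each $s_c$, and an Euler product that converges absolutely for $\operatorname{Re}s_c>1/2$. So the last sum is asymptotic to $(1-\vartheta)^bV$ times the factor of $\mathfrak c$ coming from $v\notin S$. Undoing the rescaling of the $X_c$ supplies the factors $Nv^{-1}$ in $m_v(\Sigma_v,1)$. Each $G$-extension corresponds to $|G|/|Z(G)|$ surjections. Since $\epsilon_0$ is arbitrary, the theorem follows. \qed

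\section{Estimates for the twisted sums}\label{S:proofs}

We will often separate an inequality. For real functions $u,u'$ on sets of size at most $V^C$, the indicator function of $u(x)\leq u'(y)$ is an integral of products of unimodular functions of $x$ and of $y$, against a measure of mass $O(\log V)$. To see this, replace the values by their ranks and take the Fourier expansion of an interval.

\subsection{Character sums}
Call a character $\psi$ of $\Gamma$ \emph{admissible} if it is a sum of boundedly many monomial characters, and the image of the representation is solvable of bounded order. Extend $v\mapsto\psi(\tau_v)$ completely multiplicatively. If $\psi$ is unramified outside $S\fq$, put
$$
\|\psi\|_{\fq,Y}=\max_{y\leq Y}\Bigl|\sum_{\substack{N\fn\leq y\\ \fn\text{ squarefree, prime to }S\fq}}\psi(\fn)\Bigr| .
$$
If $\psi$ has no trivial constituent, then $L(s,\psi)$ is a product of entire Hecke $L$-functions. The Dirichlet series of the sum differs from $L(s,\psi)$ by an Euler product that is $O(N\fq^\epsilon)$ for $\operatorname{Re}s\geq3/4$. If $\psi$ is unramified outside $S\mathfrak r$, the convexity bound \cite[Chapter 5]{IK} therefore gives
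\begin{equation}\label{E:convex}
\|\psi\|_{\fq,Y}\ll Y^{1-\delta}N\mathfrak r^{C}N\fq^\epsilon .
\end{equation}
In our sums $N\mathfrak r$ can be much larger than $Y$, so we need an average.

\begin{lemma}\label{L:LS}
Let $Y\geq V^\eta$, and suppose that $Y$, $J$ and the norms of all ideals below are at most $V^C$.
\begin{enumerate}
\item Let $\psi_1,\dots,\psi_J$ be admissible, and suppose that each has a constituent in common with at most $m$ of them. Then $\sum_j\|\psi_j\|_{\fq_j,Y}\ll V^\epsilon J^{1-\delta}m^\delta Y$.
\item Consider tuples of ideals with bounded norms, the product of the bounds being $J$. To some of these tuples attach one admissible $\psi$ that has no trivial constituent and is unramified outside $S\fq$, where $\fq$ is the product of the tuple. Then $\sum\|\psi\|_{\fq,Y}\ll JY^{1-\delta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Separate the inequality $N\fn\leq y_j$. The $k$-th power of the $j$-th sum is then $\sum_{N\fn\leq Y^k}b_\fn\psi_j(\fn)$, where $b_\fn\ll V^\epsilon$ does not depend on $j$, the exponents in $\fn$ are at most $k$, and $\psi_j$ is taken to vanish at the primes of $\fq_j$. By Mackey's formula, $\psi_j\bar\psi_{j'}$ is admissible. If $\psi_j$ and $\psi_{j'}$ have no common constituent, the proof of \eqref{E:convex} bounds the sum of $\psi_j\bar\psi_{j'}(\fn)$ over these $\fn$ by $Y^{k(1-\delta)}V^C$. For a large $k$ depending on $\eta$, each row of the Gram matrix therefore has absolute sum $O(mY^kV^\epsilon)$. By duality, the sum of the $2k$-th powers of our sums is $O(mY^{2k}V^\epsilon)$. Now apply H\"older's inequality.

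(2) Let $Z_0$ be a small power of $Y$. Let $\mathcal G$ be the image of the representation, and group the primes outside $S$ by the conjugacy class of their inertia group in $\mathcal G$. Let $\mathcal N$ be the normal subgroup generated by those classes whose primes have product of norm greater than $Z_0$.

We claim that $\psi=\psi_0+\psi_1$ with both terms admissible, where $\psi_0$ is the character of the $\mathcal N$-invariants. Let $\mathcal N_1\subset\mathcal N$ be abelian and normal in $\mathcal G$, and let $\chi$ be a linear character of a subgroup $\mathcal H$. Decompose $\Ind_{\mathcal H}^{\mathcal H\mathcal N_1}\chi$ under $\mathcal N_1$. The eigenspaces are lines, and $\mathcal H\mathcal N_1$ permutes them. So $\Ind_{\mathcal H}^{\mathcal G}\chi$ is a sum of monomial characters, each of which is either trivial on $\mathcal N_1$ or has no $\mathcal N_1$-invariants. Since $\mathcal N$ is solvable, the claim follows by induction.

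Write $\psi(\fn)=\sum_{\fn=\fn_0\fn_1}\psi_0(\fn_0)\psi_1(\fn_1)$, with the factors in dyadic ranges. We may assume that one factor has norm greater than $Y^{1/4}$. We sum over it, and add the other factor to the tuple. If it is $\fn_0$, use \eqref{E:convex}, where now $N\mathfrak r\leq Z_0^C$. If it is $\fn_1$, note that every constituent of $\psi_1$ is ramified at primes whose product has norm greater than $Z_0$. So two tuples giving a common constituent have a common divisor of norm greater than $Z_0$. For a given tuple, this happens for a proportion $O(V^\epsilon/Z_0)$ of all tuples. Now use (1).
\end{proof}

For $v\notin T$ write $\res_v$ for restriction to inertia. With the same suitable sign in the identifications of $A(-1)$ and $A'(-1)$, the tame pairing of $u\in H^1(K_v,A)$ and $\chi\in H^1(K_v,A')$ satisfies
\begin{equation}\label{E:tame}
\inv_v(u\cup\chi)=\begin{cases}(\res_v\chi)(u(\tau_v))&\text{if $u$ is unramified,}\\ -(\res_vu)(\chi(\tau_v))&\text{if $\chi$ is unramified.}\end{cases}
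\end{equation}
Suppose that $\pi$ has a lift. By Poitou--Tate duality, it has a lift with given inertia $(a_v)_{v\notin T}$ if and only if the character $\chi\mapsto\sum_va_v(\chi(\tau_v))$ of $H^1(\Gamma_T,A')$ is a certain fixed character.

\begin{proof}[Proof of Lemma~\ref{L:fiber}]
Fix the other active variables and the inertia at their primes. Detect the condition just stated by averaging over $\chi\in H^1(\Gamma_T,A')$. The count is then $O(V^\epsilon\sum_\chi\|\psi_\chi\|_{\fq,X_j})$, where $\psi_\chi$ is induced from the character $e(a\circ\chi)$ of the stabilizer of some $a\neq0$. All but $O(1)$ of the $\chi$ are non-zero on $\ker\pi$, and these map $\ker\pi$ onto the irreducible module $A'$. If two of the corresponding $\psi_\chi$ have a common constituent, then the two maps $\ker\pi\ra A'$ have the same kernel. So Lemma~\ref{L:LS}(1) applies with $m=O(1)$.
\end{proof}

\subsection{Poisson summation}
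\begin{lemma}\label{L:poisson}
Assume \eqref{E:normal}. Let $\kappa$ run over the solutions of $d\kappa=\pi^*\theta'$ in $C^1(\Gamma,A')$, modulo coboundaries. Choose $\gamma_\kappa\in C^2(\Gamma,\bar K^\times)$ with $d\gamma_\kappa=\pi^*\alpha_0+\pi^*\theta\cup\kappa$. Then
$$
\sum_{\rho\text{ lifts }\pi}W_\beta(\rho)=\frac{|A|}{|A'^{\Hb}|}\sum_\kappa\prod_v\frac1{|A|}\sum_{\rho_v\text{ lifts }\pi_v}w_v(\rho_v,\gamma_\kappa-\rho_v^*\varepsilon\cup\kappa).
$$
The same holds if labels are prescribed at some $v\notin T$. A label $(a,a^*)$ at $v$ then forces $\res_v\kappa=-a^*$.
\end{lemma}
\begin{proof}
Suppose first that a lift $\rho_0$ and a solution $\kappa_0$ both exist. With $\gamma=\gamma_{\kappa_0}-\rho^*\varepsilon\cup\kappa_0$, each $w_v$ is a function $F_v$ of the class of $\rho_v-\rho_0$ in $H^1(K_v,A)$. The Poisson formula for Galois cohomology (see \cite{AO}) says that
$$
\frac1{|A^\Gamma|}\sum_{u\in H^1(K,A)}\prod_vF_v(u)=\frac1{|A'^\Gamma|}\sum_{\chi\in H^1(K,A')}\prod_v\frac1{|A^{\Gamma_v}|}\sum_{u\in H^1(K_v,A)}F_v(u)e(\inv_v(u\cup\chi)).
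$$
This is our formula, with $\kappa=\kappa_0+\chi$ and $\gamma_\kappa=\gamma_{\kappa_0}+\rho_0^*\varepsilon\cup\chi$. The last assertion follows from \eqref{E:tame}.

Suppose that there is no $\kappa$. We must show that the left side vanishes. Let $m\in M$ have image $u\in A$. The standard homotopy $h_m$ between conjugation by $m$ and the identity is the alternating sum obtained by inserting $m$ as an argument. By \eqref{E:normal} we have $h_m\alpha=u\cup\theta'$. Conjugating the lifts $\tilde\rho$ by $m$ therefore gives
\begin{equation}\label{E:conj}
w_v(\rho_v+du,\gamma_v+u\cup\pi^*\theta')=w_v(\rho_v,\gamma_v).
\end{equation}
If $\pi^*\theta'$ is non-zero in $H^2(K_v,A')$, it pairs non-trivially with some $u\in A^{\Gamma_v}$, and \eqref{E:conj} gives $w_v=0$. Otherwise $\pi^*\theta'$ is a non-zero, everywhere locally trivial class. So it has non-zero Tate pairing with some locally trivial $\zeta\in H^1(K,A)$. If $\zeta_v=du_v$ and $d\xi=\zeta\cup\pi^*\theta'$, this pairing is $t=\pm\sum_v\inv_v(\xi-u_v\cup\pi^*\theta')$. By \eqref{E:conj}, $W_\beta(\rho+\zeta)=e(\pm t)W_\beta(\rho)$, so the sum over $\rho$ is zero.

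Suppose finally that $\kappa$ exists but $\pi$ has no lift. If some $\pi_v$ has no lift, the right side vanishes. Otherwise $\pi^*\theta$ is non-zero and locally trivial. Adding a locally trivial $\chi$ to $\kappa$ multiplies the term for $\kappa$ by $e(\pm t)$, where $t$ is the Tate pairing of $\chi$ with $\pi^*\theta$. So the right side again vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:pure}]
For a term outside $R_Z$, let $(j,\omega)$ be the first pair such that the product $\fn$ of the primes of $\f_j$ on $\omega$ has norm greater than $Z$. Fix $(j,\omega)$, and apply Lemma~\ref{L:poisson} to $\beta_\omega$. By (L3), outside $T$ the cochain $\kappa$ is ramified exactly at the primes whose labels are not on $\omega$.

If $\kappa$ vanishes on $\ker\pi$, then it is inflated from $\Hb$. All labels then lie on $\omega$, so $j=1$ and $\fn=\f_1$. These terms give exactly the descendants of slope $\omega$.

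For the other $\kappa$, fix all data except $\fn$, and fix $\kappa$, for which there are $O(hV^\epsilon)$ choices. Apply Lemma~\ref{L:res}(3) to the cochain $\beta_\omega+\varepsilon\cup\kappa$ on $\Gamma_{T'}\times_{\Hb}B$, where $T'$ is $T$ together with the primes of the fixed data. It shows that the term is a constant of size $O(V^\epsilon)$ times $\psi(\fn)$, for an admissible $\psi$. By Lemma~\ref{L:res}(1), the residue at $g\in c_j$ restricts on $\ker\pi$ to $\pm a\circ\kappa$, where $a\neq0$ is the image of $g$. This is non-zero, since $\kappa$ maps $\ker\pi$ onto $A'$. So $\psi$ has no trivial constituent. By Lemma~\ref{L:LS}(2), applied to $O(hV^\epsilon)$ families, these terms are negligible.
\end{proof}

\subsection{Linked components}
\begin{proof}[Proof of Proposition~\ref{P:linked}]
Separate the inequalities, and put $Nx$ and $Ny$ in dyadic ranges of sizes $X_1$ and $Y_1$. Include the classes of the $\rho_v$ for $v\in T$ among the fixed data; there are $O(V^\epsilon)$ choices. By Lemma~\ref{L:poisson} we may assume that a global $\kappa_0$ exists. Write each $w_{v,a,a^*}$ as a bounded constant times a unimodular function $F_{v,a,a^*}$ on the classes with inertia $a$, and absorb the constants into the coefficient. What remains is
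$$
\Phi(x,y)=\sum_\rho E(\rho)\prod_vF_{v,a_v,a_v^*}(\rho_v),
$$
summed over the lifts with the given classes at $T$ and the given inertia. The unimodular factor $E$ compares $\kappa_0$ with the $\kappa_v$. It does not depend on $x$ or $y$, and $E(\rho+\zeta)/E(\rho)$ does not depend on $\rho$. By the Cauchy--Schwarz inequality it suffices to show that
\begin{equation}\label{E:CS}
\sum_{\text{fixed data}}\ \sum_{x,x'}\Bigl|\sum_y\Phi(x,y)\overline{\Phi(x',y)}\Bigr|\ll h^CX_1V^{1-\delta}.
\end{equation}
Here $y$ runs over all labelled ideals of its type in its range that are prime to $x$, $x'$ and the fixed data.

Let $\mathcal U$ be the group of classes in $H^1(\Gamma_T,A)$ that are trivial at all places of $T$. Then $\Phi(x,y)$ is a character sum over a torsor under $\mathcal U$, or is an empty sum. Fix $x,x'$ for which some term of \eqref{E:CS} is non-zero. Subtracting two lifts gives $\zeta\in H^1(K,A)$, trivial at $T$, with $\res_v\zeta=a_v(x)-a_v(x')$ for $v\notin T$. Both characters of $\mathcal U$ are trivial, so Poitou--Tate duality gives $\chi\in H^1(K,A')$ with $\res_v\chi=a_v^*(x)-a_v^*(x')$ for $v\notin T$.

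Compare the term $\rho+\zeta$ of $\Phi(x,y)$ with the term $\rho$ of $\Phi(x',y)$, and fix an auxiliary lift $\rho_0$. The primes of $y$ contribute $e(\sum_{v\mid y}a^*_v(\zeta(\tau_v)))$ to the ratio. The primes of $x$ and $x'$ contribute a constant times $e(\sum_{v\mid xx'}\inv_v((\rho-\rho_0)\cup\chi))$. By reciprocity and \eqref{E:tame}, this is a constant times $e(\sum_{v\mid y}a_v(\chi(\tau_v)))$. Everything else is independent of $y$. So where it is non-zero, $\Phi(x,y)\overline{\Phi(x',y)}$ is a constant of size $O(h^2)$ times
\begin{equation}\label{E:char}
\prod_{v\mid y}e\bigl(a_v^*(\zeta(\tau_v))+a_v(\chi(\tau_v))\bigr).
\end{equation}
By duality again, it is non-zero exactly when \eqref{E:char} takes prescribed values on all $(\zeta_0,\chi_0)\in\mathcal U\times H^1(\Gamma_T,A')$. We detect this by averaging over $(\zeta_0,\chi_0)$, which only translates $(\zeta,\chi)$.

Summing \eqref{E:char} over the labellings of an ideal $\fn$ gives $\psi(\fn)$, where $\psi$ is induced from the character $e(a^*\circ\zeta+a\circ\chi)$ of the stabilizer of one label $(a,a^*)$ in the type of $y$. As the types are linked, $\psi$ is ramified at each prime dividing exactly one of $x$ and $x'$. So $\psi$ has no trivial constituent unless $x$ and $x'$ have the same underlying ideal. Those pairs contribute $O(h^2V^{1+\epsilon})$, and Lemma~\ref{L:LS}(2) bounds the rest. This proves \eqref{E:CS}.
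\end{proof}

\subsection{Non-linear twists}
Put $B'=B\times_{\Hb}B$ and $H'=H\times_{\Hb}H$, with projections $p_1,p_2$. The quotient of $H'$ by the diagonal copy of $A$ is $\Hb'=A\rtimes\Hb$. Write $q:H'\ra\Hb'$ for the quotient map, so that $q(u_1,u_2)=u_1-u_2$ on $A\times A$. Then $B'\ra H'\ra\Hb'$ is again a layer as in Subsection~\ref{SS:layer}, and $\beta'=p_1^*\beta-p_2^*\beta$ is a twist for $H'$. Put $\alpha'=d\beta'$. The two projections agree on the diagonal $A$ and induce the same map $\Hb'\ra\Hb$. By functoriality, the class of $\alpha'$ always lies in $F^1$, and it lies in $F^2$ if the class of $\alpha$ lies in $F^1$.

\begin{lemma}\label{L:diff}
Suppose that $\alpha'=d\lambda+q^*L$ for cochains $\lambda$ and $L$, and that
$$
\lambda((u,u),(u,0))=\lambda((u,0),(u,u))\quad\text{for all }u\in A.
$$
Then $\beta$ is linear.
\end{lemma}
\begin{proof}
Restricting to $A\times0$ shows that $L$ and $\alpha$ have the same class on $A$. Restricting to $A\times A$ then shows that $(\varphi_1+\varphi_2)^*\alpha=\varphi_1^*\alpha+\varphi_2^*\alpha$ in $H^3(A,\mu)$ for all endomorphisms $\varphi_1,\varphi_2$ of $A$. So this class is determined by its restrictions to cyclic subgroups.

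Put $s=(u,u)$, $t=(u,0)$ and $\varphi(x)=\lambda(s,x)-\lambda(x,s)$. On $A\times A$ we have
$$
-d\varphi(x,y)=d\lambda(s,x,y)-d\lambda(x,s,y)+d\lambda(x,y,s).
$$
Sum this over $(x,y)=(jt,t)$ for $0\leq j<\ell$. Since $p_2(t)=0$ and $q(s)=0$, we get $-\ell\varphi(t)=\sum_j\alpha(u,ju,u)$. The left side vanishes by hypothesis. The right side is the value of $\alpha$ on a generator of $H_3(\langle u\rangle,\Z)$. So the classes of $\alpha$ and $L$ vanish on $A$.

Changing $\alpha$ or $L$ by a coboundary changes $\lambda$ but preserves the hypothesis. So we may assume that both lie in $F^1C^3$. Let $\xi$ and $\xi_L$ be their images in $C^1(\Hb,H^2(A,\mu))$. Now $\lambda$ is a cocycle on $A\times A$; let $\Lambda$ be its commutator form. In the spectral sequence of the extension $H'$ of $\Hb$ by $A\times A$ we have $\pm d\Lambda=p_1^*\xi-p_2^*\xi-q^*\xi_L$. Evaluate this on pairs $((u,u),(u',0))$. We find that the bilinear form $\Lambda_0(u,u')=\Lambda((u,u),(u',0))$ satisfies $\pm d\Lambda_0=\xi$. By hypothesis $\Lambda_0$ is alternating, so it lies in $H^2(A,\mu)$. Hence $\xi$ vanishes in $E_2^{1,2}$, and the class of $\alpha$ lies in $F^2$.
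\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:nonlinear}]
Put the active variables in dyadic ranges and separate $\f_1$ from the others. Apply the Cauchy--Schwarz inequality to the sum over all the other variables and over the inertia of $\rho$ at their primes outside $T$. This sum has $O(V^{1+\epsilon}/X_1)$ terms. On expanding the square we get two values $\f_1,\f_1'$ and a pair $\rho'=(\rho_1,\rho_2):\Gamma\ra H'$, with weight
$$
W_\beta(\rho_1)\overline{W_\beta(\rho_2)}=W_{\beta'}(\rho').
$$
For $j\neq1$, the set $c_j$ is replaced by the set $c_j'$ of pairs in $c_j\times c_j$ whose two entries have the same image in $A(-1)$.

The terms with $\f_1=\f_1'$ contribute $O(h^2V^{1+\epsilon})$. In the other terms $\pi'=q\circ\rho'$ is ramified outside $T$, so it is surjective because $A$ is irreducible. It is unramified outside $T\f_1\f_1'$, so there are $O(hV^\epsilon)$ choices for it. We add the greatest common divisor of $\f_1$ and $\f_1'$ and the two cofactors to the outer variables. This gives $O(hV^\epsilon)$ sums $\cS(\beta',\phi')$ for the new layer, each of volume $O(VX_1)$. In each of them $\phi'$ is a bounded function of the outer variables times the indicator function of a box. It suffices to show that these sums are negligible.

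Suppose that $\beta'$ is linear. More than $|A|^2$ active variables remain. By Proposition~\ref{P:pure} and \eqref{E:pigeon}, with $Z^{1/C}$ in place of $Z$, we need only bound $\bar\cS(\bar\beta,\phi')$ for each descendant $\bar\beta=\beta'-\lambda$. Since $\beta$ is not linear, Lemma~\ref{L:diff} gives $u\in A$ with $\lambda((u,u),(u,0))\neq\lambda((u,0),(u,u))$. Fix a generator $\zeta$ of $\mu_n$. Choose $j\geq3$ such that the image of $c_j$ contains the element $a$ with $a(\zeta)=u$.

Every orbit in $c_j'$ contains a pair $(g_1,g_2)$ above $a$. The element $s=(g_1(\zeta),1)$ of $B'$ stabilizes this pair. Applying Lemma~\ref{L:res}(1) to $s$, the contribution of $\beta'$ is zero and that of $\lambda$ is not. So $\partial_{(g_1,g_2)}\bar\beta\neq0$. By Lemma~\ref{L:res}(3), the sum over $\f_j$ is a sum of an admissible character with no trivial constituent. Lemma~\ref{L:LS}(2) shows that $\bar\cS(\bar\beta,\phi')$ is negligible.

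If $\beta'$ is not linear, repeat the whole argument with $\beta'$ in place of $\beta$ and $\f_2$ in place of $\f_1$. The class of $\alpha'$ lies in $F^1$, so this time the new twist is linear.
\end{proof}

\section{Counting by the product of the ramified primes}\label{S:rad}
Let $\operatorname{rad}(L)=\prod_cN\f_c(L)$. This is the norm of the product of the ramified primes outside $S_0$. The omitted primes contribute a bounded factor that is determined by a specification on $S_0$.

\begin{corollary}\label{C:rad}
Suppose that $G$ has small torsion over $K$, let $\Sigma$ be a specification on $S\supset S_0$, and let $0<\eta<1/b$. The number of $G$-extensions satisfying $\Sigma$, with $\operatorname{rad}(L)\leq x$ and $N\f_c(L)\geq x^\eta$ for all $c$, is
$$
\left(\frac{(1-b\eta)^{b-1}}{(b-1)!}\,C_\Sigma+o(1)\right)x(\log x)^{b-1}.
$$
\end{corollary}
\begin{proof}
Approximate the region $\{t_c\geq x^\eta,\ \prod t_c\leq x\}$ from inside and outside by disjoint boxes, with $\vartheta$ close to $1$. These boxes satisfy \eqref{E:range} with a fixed $U$, so Theorem~\ref{T:main} holds uniformly for them. The volume of the region is asymptotic to $(1-b\eta)^{b-1}x(\log x)^{b-1}/(b-1)!$.
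\end{proof}

The extensions counted here are linearly disjoint from $K(\mu_n)$. Letting $\eta\ra0$, we find that at least $(C_\Sigma+o(1))x(\log x)^{b-1}/(b-1)!$ such disjoint extensions satisfy $\Sigma$ and have $\operatorname{rad}(L)\leq x$. Suppose that the total number of disjoint extensions satisfies the matching upper bound. Then each of these lower bounds is an asymptotic formula, and Theorem~\ref{T:K} holds for the disjoint extensions ordered by $\operatorname{rad}$.

\section{Groups with small torsion}\label{S:small}
Let $A$ be a finite $\Gamma_T$-module of exponent dividing $n$, where $T\supset S_0$. Let $L/K$ be a Galois extension of bounded degree, unramified outside $T$, over which $A$ is trivial. Inflation and restriction, together with class field theory, show that
\begin{equation}\label{E:compare}
C^{-|T|}\leq\frac{|H^1(\Gamma_T,A)|}{|\Hom_\Gamma(\Cl(L),A)|}\leq C^{|T|}.
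\end{equation}
If the primes of $T$ have product of norm $O(x)$, then $C^{|T|}\ll x^\epsilon$.

\begin{proof}[Proof of Theorem~\ref{T:small}]
A map $\Gamma_T\ra G/G_{j-1}$ has $O(|H^1(\Gamma_T,A_j)|)$ lifts to $G/G_j$. In case (2), each of these groups has order $O(x^\epsilon)$ by \eqref{E:compare}. There are $O(x)$ sets $T$, and \eqref{E:T} follows.

In case (1), a central factor has $|H^1(\Gamma_T,A_j)|\ll x^\epsilon$, by \eqref{E:compare} with $L=K$. The non-central factor becomes trivial over a quadratic extension $F/K$, and contributes $O(x^\epsilon|\Cl(F)[3]|)$. A given $F$ is unramified outside $T$ for $O(x/N\operatorname{Disc}(F/K))$ of the sets $T$. So the left side of \eqref{E:T} is at most a constant times
$$
x^{1+\epsilon}\Bigl(1+\sum_{N\operatorname{Disc}(F/K)\ll x}\frac{|\Cl(F)[3]|}{N\operatorname{Disc}(F/K)}\Bigr).
$$
Datskovsky and Wright \cite{DW} proved that $|\Cl(F)[3]|$ has bounded average over the quadratic extensions of $K$ ordered by discriminant. So the last sum is $O(\log x)$.

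In case (3), all but $O(1)$ classes in $H^1(\Gamma_T,A_i)$ give surjections onto $A_i\rtimes G/G_{i-1}$. So \eqref{E:T} follows from the assumed bound for this group and for $G/G_{i-1}$.
\end{proof}

The proof of case (1) also applies when $K=\Q$ and the one non-central factor is $(\Z/2\Z)^2$ with an action through $\Z/3\Z$, as for $\mathrm{SL}_2(\mathbb F_3)$. The input needed there is the bound $O(x^{1/2+\epsilon})$ for the number of $A_4$-quartic fields of discriminant at most $x$. The count of these fields is the subject of \cite{A4}.

\section{Further questions}\label{S:further}
The main question left open is \eqref{E:T}. For the dihedral group of order $2\ell$, with $\ell$ an odd prime, it says that the $\ell$-torsion in the class groups of quadratic extensions is $O(x^\epsilon)$ on average.

A second question is what happens outside the range \eqref{E:range}. When the conductors in an inner layer are bounded, the count is a moment of class groups, and a bound that loses $x^\epsilon$ cannot determine it. Corollary~\ref{C:rad} shows that for the product of the ramified primes it would be enough to prove that these extensions are rare. Other fair counting functions raise the same difficulty, since the types of non-minimal weight typically have small conductors.

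Finally, our method uses that each layer is abelian. We do not know whether an upper bound for the number of $G$-extensions can force their local probabilities when $G$ has a non-abelian composition factor.

\end{document}
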